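\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Local smoothing and Bochner--Riesz estimates without curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endpoint local smoothing estimate in the range $p>2(n+2)/n$ for constant coefficient dispersive equations on $\R^n$ with an arbitrary smooth real symbol. Nothing is assumed about the Hessian. As an application, the Bochner--Riesz conjecture holds in the Stein--Tomas range for every smooth hypersurface. For $C^2$ symbols this range cannot be enlarged, and we find the optimal exponent for all smaller $p\ge2$. We also show that, for each finite $k$, both conjectures fail for some $C^k$ hypersurfaces of non-zero Gaussian curvature. The main tool is a decoupling inequality for arbitrary hypersurfaces in which caps are grouped by their normals.
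\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be the graph of a real function $\phi$ on $\R^n$, $n\ge1$. The adjoint restriction operator of $S$, applied to $\hat f$, is the propagator
\[
U(t)f(x)=e^{it\phi(D)}f(x)=(2\pi)^{-n}\int_{\R^n}e^{i(x\cdot\xi+t\phi(\xi))}\hat f(\xi)\,d\xi .
\]
Fix $\chi\in C_c^\infty(\R^n)$ and put
\[
\gamma=\gamma(p)=\frac12-\frac1p,\qquad p_n=\frac{2(n+2)}n .
\]
The local smoothing problem asks for which $p\geq2$ one has
\begin{equation}\label{LS}
\|U(t)\chi(D)f\|_{L^p(\R^n\times[-R,R])}\le CR^{n\gamma}\|f\|_{L^p(\R^n)},\qquad R\ge1 .
\end{equation}
For smooth $\phi$ the right side is the standard bound at a single time $|t|\le R$, so \eqref{LS} says that the integration in time costs nothing. Focusing data show that the power of $R$ is optimal as soon as $D^2\phi$ is invertible at one point where $\chi\neq0$. A single wave packet shows that $p\ge 2(n+1)/n$ is necessary. The conjecture for the Schr\"odinger equation therefore has the following natural extension.

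\begin{conjecture}\label{conj}
If $\phi$ is smooth, then \eqref{LS} holds for $p>2(n+1)/n$.
\end{conjecture}

For the paraboloid, Rogers \cite{Ro} derived \eqref{LS}, up to a factor $R^\epsilon$, from the adjoint restriction estimate, and Rogers--Seeger \cite{RS} obtained endpoint bounds for $p>2(n+3)/(n+1)$. Miao--Zhang--Zheng \cite{MZZ}, whose paper is our starting point, reached the whole conjectured range for both restriction and local smoothing at the price of angular derivatives. Recently OpenAI \cite{OAI} released a proof of the local smoothing conjecture for the wave equation. It yields the restriction conjecture for the sphere and the elliptic paraboloid; see also \cite{Wa,Ch}. For non-degenerate phases of other signatures we refer to \cite{HI,BHR,CS}.

Much less is known when the curvature of $S$ may vanish. The classical argument of Fefferman and Stein \cite{Fe}, with the Stein--Tomas theorem \cite{To}, gives \eqref{LS} and the corresponding Bochner--Riesz bounds for $p\ge p_n$ if $\det D^2\phi\ne0$. If only $k$ principal curvatures are non-zero, Greenleaf's theorem \cite{Gr} gives $p\ge2(k+2)/k$. In general there is no restriction estimate at all. Nevertheless, Sj\"olin \cite{Sj} proved that the Bochner--Riesz theorem in the plane holds for every smooth curve; see \cite{SZ} for convex domains. For smooth surfaces in $\R^3$ one has the decouplings into flat pieces of Li--Yang \cite{LY} and Guth--Maldague--Oh \cite{GMO}, which should also yield the case $n=2$ of our estimates for smooth $\phi$, with a loss of $R^\epsilon$.

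In this paper we show that no curvature is needed in the Stein--Tomas range, in any dimension. We make no attempt to find the flat pieces of $S$. Instead we cut $S$ into caps of equal size, combine caps with the same normal in a square function, and sum over the normals in $\ell^p$. Moreover, we allow vector-valued functions whose components live on different hypersurfaces. This class is invariant under parabolic rescaling. When the normals are close to a hyperplane, it is also preserved by slicing. These two facts allow us to run the broad--narrow argument of Bourgain--Guth \cite{BG} and the iteration of Bourgain--Demeter \cite{BD,BD2} without curvature. We then remove the factor $R^\epsilon$ by applying Tao's sparse covering argument \cite{Ta} on the level sets of $\det D^2\phi$.

Our main result is as follows. We write $\phi\in C^{1,1}$ if $\nabla\phi$ is Lipschitz.

\begin{theorem}\label{thm}
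Let $n\ge1$ and $R\ge1$.

$\bullet$ If $\phi$ is smooth and $p_n<p\le\infty$, then \eqref{LS} holds. The constant depends only on $n,p,\chi$ and on bounds for finitely many derivatives of $\phi$ near $\supp\chi$.

$\bullet$ If $\phi\in C^{1,1}$ and $2\le p\le p_n$, then for every $\sigma>n\gamma/2$
\begin{equation}\label{LS2}
\|U(t)\chi(D)f\|_{L^p(\R^n\times[-R,R])}\le CR^{\frac1p+\sigma}\|f\|_{L^p(\R^n)}.
\end{equation}
\end{theorem}

Note that $1/p+n\gamma/2=n\gamma$ exactly when $p=p_n$. To describe the sharpness of the theorem, fix $\beta\in C_c^\infty((-2,2))$ with $\beta=1$ on $[-1,1]$, and consider the Bochner--Riesz multiplier
\[
m_\alpha(\xi,\tau)=\chi(\xi)\,\beta(\tau-\phi(\xi))\,(\tau-\phi(\xi))_+^\alpha .
\]

\begin{theorem}\label{neg}
Let $k\ge2$ and $1\le\ell\le n$ be integers, and let $\chi=1$ near the origin. Let $Q$ be a real quadratic form on $\R^n$ which vanishes on $\R^\ell\times\{0\}$. There is a real $\psi\in C_c^k(\R^\ell)$ of arbitrarily small $C^k$ norm such that the following holds for $\phi(\xi)=Q(\xi)+\psi(\xi_1,\dots,\xi_\ell)$ and all $2<p<\infty$. The estimate \eqref{LS2} fails for $\sigma<\ell\gamma/k$, and $m_\alpha$ is not a Fourier multiplier of $L^p(\R^{n+1})$ for $0<\alpha<\ell\gamma/k$.
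\end{theorem}

\begin{remark}
The case $Q=0$, $\ell=n$, $k=2$ shows that the exponent $n\gamma/2$ is optimal for $C^2$ phases, and that \eqref{LS} fails in this class for every $p<p_n$. Taking $Q$ non-degenerate and indefinite gives $C^k$ counterexamples with non-zero Gaussian curvature. For instance, there are $C^2$ saddle surfaces in $\R^3$ for which the conjectured Bochner--Riesz bounds fail for all $2<p<10/3$.
\end{remark}

\begin{remark}
We do not settle Conjecture \ref{conj} for $2(n+1)/n<p\le p_n$. By Theorem \ref{neg}, no fixed finite number of derivatives suffices for the whole conjectured range. Our proofs do not use \cite{OAI}.
\end{remark}

The first application concerns general dispersive equations. It covers all real polynomial symbols.

\begin{corollary}\label{cor1}
Let $m>0$, and let $P$ be a smooth real function with $|\partial^\mu P(\xi)|\le C_\mu(1+|\xi|)^{m-|\mu|}$ for all $\mu$. If $p_n<p<\infty$, then
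\[
\|e^{itP(D)}f\|_{L^p(\R^n\times[0,1])}\le C\|f\|_{W^{s,p}(\R^n)},\qquad
s=m\Big(n\Big(\frac12-\frac1p\Big)-\frac1p\Big).
\]
\end{corollary}

The second application includes the Riesz means $(1-P(D))_+^\alpha$ of every positive homogeneous elliptic polynomial.

\begin{corollary}\label{cor2}
Let $d\ge2$ and $a\in C_c^\infty(\R^d)$. Let $\varrho$ be smooth and real, with $\nabla\varrho\neq0$ on $\{\varrho=0\}\cap\supp a$. Then $a\varrho_+^\alpha$ is a Fourier multiplier of $L^p(\R^d)$ whenever
\[
\max\{p,p'\}\ge\frac{2(d+1)}{d-1}\qquad\text{and}\qquad \alpha>d\Big|\frac12-\frac1p\Big|-\frac12 .
\]
\end{corollary}

Section 2 contains notation and standard tools. In Section 3 we state the decoupling inequality and deduce Theorem \ref{thm} from it. The decoupling inequality is proved in Section 4. The corollaries and Theorem \ref{neg} are proved in Section 5.

\section{Preliminaries}

\subsection{Notation}
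We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on $n,p,\epsilon,\phi,\chi$ and on the parameter $\Lambda$ below. For a vector-valued function, $|\cdot|$ denotes the $\ell^2$ norm of its value.

For dyadic $\delta\le1$, let $\cD_\delta$ be the set of cubes $\theta=c_\theta+[0,\delta)^n$ with $c_\theta\in\delta\Z^n$. Let $\cQ_\delta$ consist of those contained in $[0,1)^n$. Choose $\varphi\in C_c^\infty((-1,1)^n)$ whose integer translates sum to $1$, and $\tilde\varphi\in C_c^\infty((-2,2)^n)$ equal to $1$ on $\supp\varphi$. Put $\varphi_\theta(\xi)=\varphi((\xi-c_\theta)/\delta)$, define $\tilde\varphi_\theta$ likewise, and let $f_\theta=\varphi_\theta(D)f$.

On any space $\R^d$, we denote by $\eta$ a Schwartz function with $|\eta|\ge1$ on $[-2,2]^d$ and Fourier support in the unit ball. We put $w_r(z)=r^{-d}(1+|z|/r)^{-d-1}$. Then $w_r*w_{r'}\lesssim w_{r'}$ for $r\le r'$, and $w_r(z)\sim w_r(z')$ for $|z-z'|\lesssim r$. If $H$ has Fourier support in a ball of radius $O(1/r)$, then
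\begin{equation}\label{lc}
|H|^s\lesssim |H|^s*w_r,\qquad 1\le s<\infty .
\end{equation}
In particular, if $r\sim1$ and the points $z_j$ lie in distinct cubes of the unit lattice, then
\begin{equation}\label{samp}
\sum_j|H(z_j)|^p\lesssim\|H\|_p^p .
\end{equation}

\subsection{Square functions and multilinear Kakeya}

\begin{lemma}\label{sq}
Let $2\le p<\infty$.

{\rm(a)} $\|(f_\theta)_{\theta\in\cD_\delta}\|_p\lesssim\|f\|_p$.

{\rm(b)} Let $p\le p_n$. Let $m_\theta$ be supported in $\{|\xi-c_\theta|_\infty\le2\delta\}$, with $|m_\theta|\le1$ and Lipschitz constant at most $1/\delta$. Then $\|(m_\theta(D)g_\theta)_\theta\|_p\lesssim\|(g_\theta)_\theta\|_p$ for arbitrary functions $g_\theta$.

{\rm(c)} If $H_j$, $0\le j<K$, are vector-valued functions with Fourier support in $\{|\xi_n-j/K|\le\Lambda/K\}$, then $\|\sum_jH_j\|_p\lesssim K^\gamma\|(H_j)_j\|_p$.
\end{lemma}

\begin{proof}
Part (a) is classical; see \cite{RdF}.

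For (b), modulation and scaling reduce matters to $\delta=1$ and $c_\theta=0$. Split each kernel smoothly into pieces $k^j_\theta$ supported where $1+|x|\sim2^j$. The Lipschitz bound gives $\|\widehat{k^j_\theta}\|_\infty+\|k_\theta^j\|_2\lesssim2^{-j}$. So the $j$th operator has norm $O(2^{-j})$ on $L^2(\ell^2)$. By Cauchy--Schwarz it has norm $O(2^{-j+jn/2})$ on $L^\infty(\ell^2)$. Interpolate and sum in $j$, using $n\gamma<1$.

For (c), write $H_j=\psi_j*H_j$, with convolution in $x_n$, where $\psi_j(s)=K^{-1}e^{ijs/K}\psi(s/K)$ and $\psi$ is a Schwartz function with $\hat\psi=1$ on $[-\Lambda,\Lambda]$. The map $(H_j)\mapsto\sum\psi_j*H_j$ has norm $O(1)$ on $L^2$ by Plancherel, and $O(K^{1/2})$ on $L^\infty$ by Cauchy--Schwarz. Interpolate.
\end{proof}

We use the multilinear Kakeya inequality of Bennett--Carbery--Tao \cite{BCT} in the endpoint form due to Guth \cite{Gu}.

\begin{lemma}\label{MK}
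Let $\mathbb T_0,\dots,\mathbb T_n$ be finite families of measurable subsets of $\R^{n+1}$. Suppose that each $T$ lies within distance $O(r)$ of a line with direction $(-v_T,1)$, where $|v_T|\lesssim1$. Suppose also that $|\det(v_{T_1}-v_{T_0},\dots,v_{T_n}-v_{T_0})|\ge\nu>0$ whenever $T_i\in\mathbb T_i$. Then for $a_T\ge0$
\[
\int\prod_{i=0}^n\Big(\sum_{T\in\mathbb T_i}a_T1_T\Big)^{1/n}\le C_\nu r^{n+1}\prod_{i=0}^n\Big(\sum_{T\in\mathbb T_i}a_T\Big)^{1/n}.
\]
\end{lemma}

\section{Proof of Theorem \ref{thm}}

Let $\Lambda\ge1$. A \emph{$(\delta,\Lambda)$-system} consists of a finite set $A$, real functions $\phi_a\in C^{1,1}(\R^n)$ with
\[
|\nabla\phi_a(0)|_\infty\le\Lambda,\qquad |\nabla\phi_a(\xi)-\nabla\phi_a(\xi')|\le\Lambda|\xi-\xi'|\qquad(a\in A),
\]
and functions $F_{a,\theta}\in L^2(\R^{n+1})$, $a\in A$, $\theta\in\cQ_\delta$, with
\[
\supp\widehat{F_{a,\theta}}\subset\big\{(\xi,\tau):|\xi-c_\theta|_\infty\le\Lambda\delta,\ |\tau-\phi_a(\xi)|\le\Lambda\delta^2\big\}.
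\]
We call $\nabla\phi_a(c_\theta)$ the \emph{velocity} of $(a,\theta)$. For $\omega\in\cD_\delta$ we write $(a,\theta)\to\omega$ if this velocity lies in $\omega$. Define
\[
F=\Big(\sum_\theta F_{a,\theta}\Big)_{a\in A},\qquad
S_\omega=\Big(\sum_{(a,\theta)\to\omega}|F_{a,\theta}|^2\Big)^{1/2},\qquad
\|F\|_{p,\delta}=\Big(\sum_{\omega\in\cD_\delta}\|S_\omega\|_p^p\Big)^{1/p}.
\]

\begin{proposition}\label{dec}
Let $2\le p\le p_n$ and $\epsilon>0$. Every $(\delta,\Lambda)$-system satisfies
\[
\|F\|_p\le C_{n,p,\Lambda,\epsilon}\,\delta^{-n\gamma-\epsilon}\|F\|_{p,\delta}.
\]
\end{proposition}

The constant does not depend on $A$ or on the phases. We take the proposition for granted until Section 4.

\subsection{The estimate with a loss}
After an affine change of frequency variables and a cut-off, we may assume that $\supp\chi\subset[0,\frac12]^n$ and that $\phi$ has compact support. We take $f$ in $L^2\cap L^p$.

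Let $\delta\le1/2$. Let $b$ be supported in $[0,\frac12]^n$, with $|b|\lesssim1$ and Lipschitz constant $O(1/\delta)$. Put
\[
u=U(t)b(D)f,\quad u_\theta=U(t)b(D)f_\theta,\quad
\mathbf u_\omega=(u_\theta)_{\theta\to\omega},\quad \mathbf f_\omega=(f_\theta)_{\theta\to\omega},
\]
where $\theta\in\cQ_\delta$, and $\theta\to\omega$ means $\nabla\phi(c_\theta)\in\omega$. For $\theta\to\omega$, the multiplier $e^{it(\phi(\xi)-c_\omega\cdot\xi)}b\tilde\varphi_\theta$ has Lipschitz constant $O(\delta^{-1}+\delta|t|)$. Hence Lemma \ref{sq}(a),(b) gives, for $2\le p\le p_n$,
\begin{equation}\label{fixed}
\|\mathbf u_\omega(\cdot,t)\|_p\lesssim(1+\delta^2|t|)\|\mathbf f_\omega\|_p,\qquad
\sum_\omega\|\mathbf f_\omega\|_p^p\le\|(f_\theta)_\theta\|_p^p\lesssim\|f\|_p^p .
\end{equation}

Take $\delta\sim R^{-1/2}$. The functions $\eta(t/R)u_\theta$ form a $(\delta,O(1))$-system with a single phase. Proposition \ref{dec} and \eqref{fixed} show that
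\begin{equation}\label{loss}
\|\eta(t/R)u\|_{L^p(\R^{n+1})}\lesssim R^{\frac1p+\frac{n\gamma}2+\epsilon}\|f\|_p,\qquad 2\le p\le p_n,
\end{equation}
whenever $b$ has Lipschitz constant $O(R^{1/2})$. The choice $b=\chi$ proves \eqref{LS2}.

\subsection{Removal of the loss}
Let $\phi$ now be smooth, and let $J=\det D^2\phi$. Fix a dyadic $\kappa_*\ge2$ with $\kappa_*\sim R^{1/8}$. Write $\chi=\sum b_\kappa$, summed over dyadic $1\le\kappa\le\kappa_*$, where
\[
b_1=\chi(1-\beta(J)),\qquad b_{\kappa_*}=\chi\beta(\kappa_*J/2),
\]
and $b_\kappa=\chi\big(\beta(\kappa J/2)-\beta(\kappa J)\big)$ for $1<\kappa<\kappa_*$. Then $|\partial^\mu b_\kappa|\lesssim\kappa^{|\mu|}$. On $\supp b_\kappa$ we have $|J|\lesssim1/\kappa$, and $|J|\sim1/\kappa$ if $\kappa<\kappa_*$.

\begin{lemma}\label{infty}
For $|t|\le R$ we have $\|U(t)b_\kappa(D)f\|_\infty\lesssim\kappa^{-1/2}R^{n/2}\|f\|_\infty$.
\end{lemma}

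\begin{proof}
Let $k_t$ be the kernel, and let $\Omega$ be the $R\kappa^{-2}$-neighbourhood of $-t\nabla\phi(\supp b_\kappa)$. Cover $\supp b_\kappa$ by $O(\kappa^n)$ cubes of side $1/\kappa$. On each of them $\nabla\phi$ is affine up to an error $O(\kappa^{-2})$. The singular values of the linear part satisfy $s_i\lesssim1$ and $\prod s_i\lesssim1/\kappa$. So each cube contributes to $\Omega$ a set of measure
\[
\lesssim (R/\kappa)^n\prod_i(s_i+\kappa^{-1})\lesssim R^n\kappa^{-n-1}.
\]
Thus $|\Omega|\lesssim R^n/\kappa$, and Plancherel's theorem gives $\int_\Omega|k_t|\lesssim\kappa^{-1/2}R^{n/2}$.

Next let $\delta\sim R^{-1/2}$ and $\xi_\theta\in\supp(b_\kappa\varphi_\theta)$. The part of $k_t$ coming from $\varphi_\theta$ is $O_M(\delta^n(1+\delta|x+t\nabla\phi(\xi_\theta)|)^{-M})$ for every $M$. Since $\delta R\kappa^{-2}\gtrsim R^{1/4}$, we get $\int_{\Omega^c}|k_t|\lesssim1$.
\end{proof}

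\begin{lemma}\label{points}
Let $p=p_n$ and $u=U(t)b_\kappa(D)f$. Let $Z\subset\R^n\times[-R,R]$ consist of $N$ points in distinct cubes of the unit lattice. Then
\[
\sum_{z\in Z}|u(z)|^p\lesssim(\kappa N)^\epsilon R^{2}\|f\|_p^p .
\]
\end{lemma}

\begin{proof}
At this exponent $n\gamma p=2$ and $(n+2)\gamma=1$. By \eqref{samp} and \eqref{loss},
\begin{equation}\label{crude}
\sum_{z\in Z}|u(z)|^p\lesssim R^{2+\epsilon}\|f\|_p^p .
\end{equation}
This settles the case $\kappa=\kappa_*$, so we assume $\kappa<\kappa_*$.

\emph{Step 1: sparse families.} Let $\rho\ge4\kappa^2N$, and let $Y\subset Z$ be $\rho^{C_*}$-separated, where $C_*$ is a large constant depending on $n$. We claim that
\begin{equation}\label{sparse}
\sum_{z\in Z,\ \operatorname{dist}(z,Y)\le2\rho}|u(z)|^p\lesssim\rho^\epsilon R^2\|f\|_p^p .
\end{equation}
By \eqref{crude} we may assume $\rho\le R$. Put $\eta_y(z)=\eta((z-y)/\rho)$ and $T_yg=\eta_yU(t)b_\kappa(D)g$. Then $\|T_y\|_{2\to2}^2\lesssim\rho$. We also have
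\[
\Big|\int e^{i(x\cdot\xi+t\phi(\xi))}|b_\kappa(\xi)|^2\,d\xi\Big|\lesssim\kappa^{C}(1+|x|+|t|)^{-1/2}.
\]
For $|x|\gg|t|$ this follows by integration by parts. Otherwise we split the support into cubes of side $c/\kappa$. On each cube some second directional derivative of $\phi$ has size $\gtrsim1/\kappa$, so van der Corput's lemma applies. Estimating the Hilbert--Schmidt norm, we obtain $\|T_yT_{y'}^*\|\lesssim\kappa^C\rho^{n+2}|y-y'|^{-1/2}\lesssim1/N$ for $y\ne y'$. Schur's test gives
\begin{equation}\label{L2}
\sum_{y\in Y}\|T_yg\|_2^2\lesssim\rho\|g\|_2^2 .
\end{equation}

Choose a dyadic $\delta\in(\frac12\rho^{-1/2},\rho^{-1/2}]$. For each $y$, the functions $\eta_yu_\theta$ form a $(\delta,O(1))$-system. Let $W=\sum_y|\eta_y|^p$. By \eqref{samp} and Proposition \ref{dec}, the left side of \eqref{sparse} is $\lesssim\delta^{-2-\epsilon}\sum_\omega\int W|\mathbf u_\omega|^p$. In view of \eqref{fixed}, it remains to prove
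\begin{equation}\label{tube}
\int W|\mathbf u_\omega|^p\lesssim(\delta R)^2\|\mathbf f_\omega\|_p^p .
\end{equation}
Note that $(\delta R)^2\gtrsim R$ and $W\lesssim1$. For $|t|\ge2R$ we have $W\lesssim(|t|/\rho)^{-p-2}$, so \eqref{fixed} disposes of this region.

Write $\mathbf u_\omega=\mathbf T\mathbf f_\omega$, where $\mathbf T\mathbf g=(U(t)(b_\kappa\tilde\varphi_\theta)(D)g_\theta)_{\theta\to\omega}$. Each component of $\eta_y\mathbf T\mathbf g$ has Fourier support of measure $O(\delta^{n+2})$. Its $L^p$ norm is therefore at most $C\delta$ times its $L^2$ norm. Minkowski's inequality and \eqref{L2} give
\begin{equation}\label{2p}
\int W|\mathbf T\mathbf g|^p\lesssim(\delta^2\rho\|\mathbf g\|_2^2)^{p/2}\lesssim\|\mathbf g\|_2^p .
\end{equation}
Tile $\R^n$ by cubes $Q$ of side $C\delta R$, with $C$ large. For $|t|\le2R$ and $|x+tc_\omega|\ge C\delta R$, integration by parts bounds all the kernels in $\mathbf T$ by a constant times $w_{1/\delta}(x+tc_\omega)$. Hence, when $|t|\le 2R$ and $x+tc_\omega\in Q$,
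\[
|\mathbf u_\omega(x,t)|\lesssim|\mathbf T(1_{3Q}\mathbf f_\omega)(x,t)|+(|\mathbf f_\omega|*w_{1/\delta})(x+tc_\omega).
\]
The second term contributes $O(R\|\mathbf f_\omega\|_p^p)$ in total. By \eqref{2p} and H\"older's inequality, the first contributes $O((\delta R)^{n\gamma p}\|\mathbf f_\omega\|^p_{L^p(3Q)})$ for each $Q$. Summing over $Q$ proves \eqref{tube}, and hence \eqref{sparse}.

\emph{Step 2: covering.} We follow \cite{Ta}. Fix an integer $L$, and let $\rho_0=4\kappa^2N$ and $\rho_{l+1}=2\rho_l^{C_*}$. For $z\in Z$, let $l<L$ be the first index for which $\#(Z\cap B(z,\rho_{l+1}))\le N^{(l+1)/L}$. Then also $\#(Z\cap B(z,\rho_l))\ge N^{l/L}$.

Among the points with index $l$, choose a maximal $2\rho_l$-separated set. The two counting bounds show that at most $N^{1/L}$ chosen points lie within $\rho_{l+1}/2$ of any one of them. So the chosen points split into $O(N^{1/L})$ sets which are $\rho_l^{C_*}$-separated. Applying \eqref{sparse} to each of these sets, we bound the sum over $Z$ by $C_{\epsilon'}LN^{1/L}\rho_L^{\epsilon'}R^2\|f\|_p^p$. Take $L$ large and then $\epsilon'$ small.
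\end{proof}

We can now prove \eqref{LS}. The case $p=\infty$ follows by summing Lemma \ref{infty} over $\kappa$. Let $p_n<p<\infty$. For $|t|\le R$, the kernel of $U(t)\chi(D)$ is $O(|x|^{-n-1})$ when $|x|\ge CR$. So we may assume that $f$ is supported in a cube of side $O(R)$.

Fix $q\in(p_n,p)$. Consider the suprema of $|U(t)b_\kappa(D)f|$ over the unit lattice cubes, restricted to $|t|\le R$. By Lemma \ref{points}, the $N$th largest of them is $\lesssim\kappa^\epsilon N^{\epsilon-1/p_n}R^{n\gamma(p_n)}\|f\|_{p_n}$. Therefore
\[
\|U(t)b_\kappa(D)f\|_{L^q(\R^n\times[-R,R])}\lesssim\kappa^\epsilon R^{n\gamma(p_n)}\|f\|_{p_n}.
\]
We interpolate this with Lemma \ref{infty}. With $\tilde p=pp_n/q<p$ and $\epsilon$ small, we obtain for some $c>0$
\[
\|U(t)b_\kappa(D)f\|_{L^p(\R^n\times[-R,R])}\lesssim\kappa^{-c}R^{n\gamma(\tilde p)}\|f\|_{\tilde p}\lesssim\kappa^{-c}R^{n\gamma(p)}\|f\|_p .
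\]
Summation over dyadic $\kappa$ completes the proof of Theorem \ref{thm}. \qed

\section{The decoupling inequality}

We prove Proposition \ref{dec} by induction on $n$, for all $\Lambda$ at once. Let $D(\delta)$ be the least constant such that every $(\delta,\Lambda)$-system satisfies
\[
\|F\|_p\le D(\delta)\cN,\qquad\text{where }\ \cN=\delta^{-n\gamma}\|F\|_{p,\delta}.
\]
The velocities are bounded, so only $O(\delta^{-n})$ of the functions $S_\omega$ are non-zero. The inequalities of Cauchy--Schwarz and H\"older then give $D(\delta)\lesssim\delta^{-n/2}$.

\subsection{Rescaling and interpolation}
For dyadic $\rho\in[\delta,1]$ and $I\in\cQ_\rho$, put $F_{a,I}=\sum_{\theta\subset I}F_{a,\theta}$. These functions form a $(\rho,\Lambda)$-system with the same $F$. This defines $S_\omega$ for $\omega\in\cD_\rho$, and also $\|F\|_{p,\rho}$.

\begin{lemma}\label{resc}
We have $\rho^{-n\gamma}\|F\|_{p,\rho}\le D(\delta/\rho)\cN$.
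\end{lemma}

\begin{proof}
Fix $\omega\in\cD_\rho$. For $(a,I)\to\omega$ and $\theta\subset I$, define new phases and functions by
\begin{gather*}
\phi_{a,I}(\zeta)=\rho^{-2}\big(\phi_a(c_I+\rho\zeta)-\phi_a(c_I)-\rho c_\omega\cdot\zeta\big),\\
F_{a,\theta}(x,t)=e^{i(x\cdot c_I+t\phi_a(c_I))}\,G_{(a,I),(\theta-c_I)/\rho}\big(\rho(x+tc_\omega),\rho^2t\big).
\end{gather*}
They form a $(\delta/\rho,\Lambda)$-system indexed by the pairs $(a,I)\to\omega$. The change of variables is the same for all these pairs. Velocities are transformed by $v\mapsto(v-c_\omega)/\rho$, which maps $\cD_\delta$ onto $\cD_{\delta/\rho}$. Hence
\[
\|S_\omega\|_p^p\le\big(D(\delta/\rho)(\delta/\rho)^{-n\gamma}\big)^p\sum_{\omega'\in\cD_\delta}\|S_{\omega,\omega'}\|_p^p ,
\]
where $S_{\omega,\omega'}^2$ is the part of the sum $S_{\omega'}^2$ with $\theta\subset I$ and $(a,I)\to\omega$. Since $\sum_\omega S_{\omega,\omega'}^2=S_{\omega'}^2$ and $p\ge2$, summing over $\omega$ gives the lemma.
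\end{proof}

If $I\in\cQ_\rho$ and $(a,I)\to\omega$, then $F_{a,I}$ has Fourier support in the box
\[
|\xi-c_I|_\infty\le C\rho,\qquad|\tau-\phi_a(c_I)-c_\omega\cdot(\xi-c_I)|\le C\rho^2 .
\]
So $F_{a,I}=\psi_{a,I}*F_{a,I}$, where $\widehat{\psi_{a,I}}$ is a bump function supported in the doubled box and
\begin{equation}\label{Psi}
|\psi_{a,I}(x,t)|\lesssim\Psi_\omega(x,t):=\rho^{n+2}\big(1+\rho|x+tc_\omega|+\rho^2|t|\big)^{-2n-5}.
\end{equation}
Take $\rho=\delta$. For arbitrary $H_{a,\theta}\in L^2$, the functions $\psi_{a,\theta}*H_{a,\theta}$ form a $(\delta,\Lambda')$-system with $\Lambda'=O(1)$. The majorant \eqref{Psi} depends only on $\omega$, so these convolutions are bounded for the norm $\|\cdot\|_{p,\delta}$. We may therefore interpolate the linear map $(H_{a,\theta})\mapsto(\sum_\theta\psi_{a,\theta}*H_{a,\theta})_a$. For $p=2$ the proposition follows from Plancherel's theorem. So \emph{from now on we assume $p=p_n$.}

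Let $K$ be a large dyadic number. Dependence of constants on $K$ will be shown by a subscript.

\subsection{Velocities near a hyperplane}

\begin{lemma}\label{narrow}
Let $(G_{a,I})$ be a $(1/K,O(1))$-system in which the velocities of all non-zero $G_{a,I}$ lie within $O(1/K)$ of an affine hyperplane of $\R^n$. Then $\|G\|_p\lesssim K^{n\gamma+\epsilon}\|G\|_{p,1/K}$.
\end{lemma}

\begin{proof}
After a permutation of the coordinates, these velocities $v=(v',v_n)$ satisfy
\begin{equation}\label{plane}
v_n=e\cdot v'+c+O(1/K)
\end{equation}
for some $c\in\R$ and $e\in\R^{n-1}$ with $|e|_\infty\le1$. Write $I=I'\times I_j$, where $I_j=[j/K,(j+1)/K)$, and put $G_{a,j}=\sum_{I'}G_{a,I'\times I_j}$. Lemma \ref{sq}(c) gives
\begin{equation}\label{flat}
\|G\|_p\lesssim K^\gamma\|(G_{a,j})_{a,j}\|_p .
\end{equation}
If $n=1$, only $O(1)$ cubes $\omega$ occur, and we are done.

Let $n\ge2$. For $y\in\R$ define
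\[
H^y_{(a,j),I'}(x',t)=e^{-i\frac jK(e\cdot x'-ct)}\,G_{a,I'\times I_j}(x',\,y+e\cdot x'-ct,\,t).
\]
A frequency $(\xi,\tau)$ of $G_{a,I}$ becomes $(\zeta,\tau')=(\xi'+he,\tau-hc)$, where $h=\xi_n-j/K=O(1/K)$. With $v=\nabla\phi_a(c_I)$, Taylor's formula and \eqref{plane} give
\[
\phi_a(\xi)-\phi_a(\zeta,j/K)=h(v_n-e\cdot v')+O(K^{-2})=hc+O(K^{-2}).
\]
Thus $\tau'=\phi_a(\zeta,j/K)+O(K^{-2})$ and $\zeta=c_{I'}+O(1/K)$. So $H^y$ is a $(1/K,O(1))$-system in dimension $n-1$. Its indices are the pairs $(a,j)$, its phases are $\phi_a(\cdot,j/K)$, and its velocities are the vectors $v'$.

Since $p_n<p_{n-1}$, the induction hypothesis applies to $H^y$. Integrating its $p$th power in $y$, we get
\[
\|(G_{a,j})_{a,j}\|_p^p\lesssim K^{p((n-1)\gamma+\epsilon)}\sum_{\omega'}\Big\|\Big(\sum_{(a,I):\,v'\in\omega'}|G_{a,I}|^2\Big)^{1/2}\Big\|_p^p .
\]
Here $\omega'$ runs over the dyadic cubes of side $1/K$ in $\R^{n-1}$. By \eqref{plane}, only $O(1)$ cubes $\omega$ occur above each $\omega'$. Together with \eqref{flat}, this proves the lemma.
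\end{proof}

\subsection{Transversal velocities}
Let $\delta\le1/K$, $C_1=\sqrt n(\Lambda+2)$ and $C_0=4nC_1$. We call $\omega_0,\dots,\omega_n\in\cD_{1/K}$ \emph{transversal} if each $c_{\omega_i}$ is at distance more than $C_0/K$ from the affine span of the others. In that case $|\sum_{i\ge1}s_i(c_{\omega_i}-c_{\omega_0})|\ge C_0|s|_\infty/K$ for all $s\in\R^n$. Consequently
\begin{equation}\label{trans}
|\det(v_1-v_0,\dots,v_n-v_0)|\gtrsim K^{-n}\qquad\text{if }|v_i-c_{\omega_i}|\le C_1/K .
\end{equation}

Fix a transversal tuple. Let $F^i$ be the system in which we keep $F_{a,\theta}$ if $(a,I)\to\omega_i$, where $\theta\subset I\in\cQ_{1/K}$, and replace it by $0$ otherwise. Denote its square functions by $S^i_\omega$. If $\omega$ has side at most $1/K$ and $S_\omega^i\neq0$, then $|c_\omega-c_{\omega_i}|\le C_1/K$. For dyadic $r\in[K,1/\delta]$ put
\[
E_i^r=\sum_{\omega\in\cD_{1/r}}(S^i_\omega)^2*w_r,\qquad
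M(r)=\Big\|\prod_{i=0}^n(E_i^r)^{\frac1{2(n+1)}}\Big\|_p .
\]

\begin{lemma}\label{iter}
We have $M(r)\lesssim D(r\delta)\cN$. If $r^2\le1/\delta$, then
\[
M(r)\lesssim_K M(r^2)^{1/2}\big(D(r\delta)\cN\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Since $\|F^i\|_{p,\delta}\le\|F\|_{p,\delta}$, Lemma \ref{resc} gives
\begin{equation}\label{Fi}
r^{n\gamma}\|F^i\|_{p,1/r}\le D(r\delta)\cN .
\end{equation}
The first assertion follows, because $\|E_i^r\|_{p/2}\lesssim\sum_\omega\|S^i_\omega\|_p^2\lesssim r^{2n\gamma}\|F^i\|_{p,1/r}^2$.

For the second, put $s=\frac{n+2}{n+1}$, so that $\frac p{2(n+1)}=\frac sn$. Tile $\R^{n+1}$ by cubes $B$ of side $r^2$ with centres $z_B$, and let $w_B=w_{r^2}(\cdot-z_B)$. Fix $B$ and put
\[
e_{i,\omega}=\|S^i_\omega\|^2_{L^{2s}(w_B)},\qquad e_i=\sum_{\omega\in\cD_{1/r}} e_{i,\omega}.
\]
We first show that
\begin{equation}\label{infl}
\int_B\prod_i(E_i^r)^{s/n}\lesssim_K|B|\prod_ie_i^{s/n}.
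\end{equation}
By \eqref{Psi} we have $(S_\omega^i)^2\lesssim(S_\omega^i)^2*\Psi_\omega$. Omitting the terms with $e_{i,\omega}=0$, we obtain from H\"older's inequality
\[
(E_i^r)^s\lesssim e_i^{s-1}\sum_\omega e_{i,\omega}^{1-s}H_{i,\omega},\qquad
H_{i,\omega}=(S_\omega^i)^{2s}*w_r*\Psi_\omega .
\]
Cover $B$ by those tubes
\[
T=\{(x,t):x+tc_\omega\in r(k+[0,1)^n),\ t\in I_B\},\qquad k\in\Z^n,
\]
which meet it, where $I_B$ is the time interval of $B$. These tubes are disjoint, have measure $r^{n+2}$, and lie in a fixed dilate $CB$. By the form of $\Psi_\omega$, the function $H_{i,\omega}$ varies by a bounded factor on each of them. Hence
\[
\sum_T\sup_TH_{i,\omega}\lesssim r^{-n-2}\int_{CB}H_{i,\omega}\lesssim r^{-n-2}|B|\,e_{i,\omega}^s=r^ne^s_{i,\omega},
\]
where we used $w_B*w_r*\Psi_\omega\lesssim w_B$. So on $B$ we have $(E_i^r)^s\le\sum_Ta_T1_T$, the sum running over the tubes of all $\omega$, with $\sum_Ta_T\lesssim r^ne_i^s$. Now \eqref{infl} follows from Lemma \ref{MK} and \eqref{trans}.

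Since $\frac1{2s}=\frac12(\frac12+\frac1p)$, we have
\[
e_i\le\Big(\sum_\omega\|S^i_\omega\|^2_{L^2(w_B)}\Big)^{1/2}\Big(\sum_\omega\|S^i_\omega\|^2_{L^p(w_B)}\Big)^{1/2}.
\]
As $w_1\sim w_1*|\eta|^2$, the weight $w_B$ is comparable to one with Fourier support in $B(0,2r^{-2})$. So, for each $a$, the pieces at scale $r^{-2}$ are almost orthogonal in $L^2(w_B)$. The first sum is therefore $\lesssim E_i^{r^2}(z_B)\lesssim\inf_BE_i^{r^2}$. By H\"older's inequality the second factor is $\lesssim r^{n\gamma}Y_i(B)$, where $Y_i(B)^p=\sum_\omega\|S_\omega^i\|^p_{L^p(w_B)}$.

We insert these bounds into \eqref{infl} and sum over $B$, using H\"older's inequality once more:
\[
M(r)^p\lesssim_KM(r^2)^{p/2}\prod_{i=0}^n\Big(r^{n\gamma p}\sum_B|B|Y_i(B)^p\Big)^{\frac1{2(n+1)}}.
\]
Since $\sum_B|B|w_B\lesssim1$, the inner sum is $\lesssim\|F^i\|_{p,1/r}^p$. We conclude by \eqref{Fi}.
\end{proof}

\subsection{Proof of Proposition \ref{dec}}
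We claim that for every dyadic $r\in[K,1/\delta]$
\begin{equation}\label{BN}
\|F\|_p\le C_\epsilon K^\epsilon D(K\delta)\cN+C_Kr^{n/2}\max M(r),
\end{equation}
where the maximum is taken over transversal tuples.

Tile $\R^{n+1}$ by cubes $B$ of side $K^2$. For a given $B$ and $\omega\in\cD_{1/K}$, let $h_\omega=\|S_\omega\|_{L^p(B)}$ and $h=\max h_\omega$. We may assume $h>0$. Call $\omega$ \emph{significant} if $h_\omega\ge K^{-2n}h$. Call $B$ \emph{narrow} if all significant $c_\omega$ lie within $C_0/K$ of an affine hyperplane, and \emph{broad} otherwise.

$\bullet$ Case 1: $B$ is narrow. By Cauchy--Schwarz, the pairs $(a,I)$ belonging to insignificant cubes contribute $\lesssim K^{n/2}K^nK^{-2n}h\le h$ to $\|F\|_{L^p(B)}$. Let $\eta_B(z)=\eta((z-z_B)/K^2)$. We apply Lemma \ref{narrow} to the functions $\eta_BF_{a,I}$ belonging to significant cubes. This gives
\[
\|F\|^p_{L^p(B)}\lesssim K^{p(n\gamma+\epsilon)}\sum_\omega\|\eta_BS_\omega\|_p^p .
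\]
Summing over $B$ and using Lemma \ref{resc}, we obtain the first term of \eqref{BN}.

$\bullet$ Case 2: $B$ is broad. Choose significant $\omega_0,\dots,\omega_n$ whose corners span a simplex of maximal volume. They are transversal. Indeed, if a vertex were within $C_0/K$ of the opposite hyperplane, then by maximality so would be every significant corner. By Cauchy--Schwarz and \eqref{lc},
\[
\sup_BS_{\omega_i}^2\le r^n\sup_B\sum_{\omega\in\cD_{1/r}}(S^i_\omega)^2\lesssim_Kr^n\inf_BE_i^r .
\]
Hence
\[
\|F\|_{L^p(B)}\lesssim_Kh\lesssim_K\prod_ih_{\omega_i}^{\frac1{n+1}}\lesssim_Kr^{n/2}\Big\|\prod_i(E_i^r)^{\frac1{2(n+1)}}\Big\|_{L^p(B)}.
\]
Summing $p$th powers over $B$ and over the $O_K(1)$ tuples gives the second term. This proves \eqref{BN}.

Let $\lambda\le n/2$ be the infimum of those $\lambda'\ge0$ for which $D(\delta)\lesssim\delta^{-\lambda'}$. We must show that $\lambda=0$. Suppose not. Choose an integer $L$ with $\lambda L\ge n+4$ and $2^{-L}<\lambda$, and put $\lambda_\pm=\lambda\pm2^{-L}$.

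Let $r$ be the largest dyadic number with $r^{2^L}\le1/\delta$, and let $\delta$ be so small that $r\ge K$. Put $r_j=r^{2^j}$. Iterating Lemma \ref{iter} and using $D(\delta)\lesssim\delta^{-\lambda_+}$, we get
\[
M(r)\lesssim_{K,L}\cN\,D(r_L\delta)^{2^{-L}}\prod_{j=0}^{L-1}D(r_j\delta)^{2^{-j-1}}\lesssim_{K,L}\cN\,\delta^{-\lambda_+}r^{-\lambda L/2}.
\]
Since $r\sim\delta^{-2^{-L}}$, it follows that
\[
r^{n/2}M(r)\lesssim_{K,L}\cN\delta^{-\lambda_+}r^{-2}\lesssim\cN\delta^{-\lambda_-}.
\]
Take $\epsilon=\lambda_-/2$ in \eqref{BN}, and fix $K$ so large that $C_\epsilon K^{-\epsilon}\le1/2$. Then for all small $\delta$
\[
\delta^{\lambda_-}D(\delta)\le\tfrac12(K\delta)^{\lambda_-}D(K\delta)+C_{K,L}.
\]
Thus $D(\delta)\lesssim\delta^{-\lambda_-}$, contrary to the definition of $\lambda$. \qed

\section{Applications and counterexamples}

\subsection{Proof of Corollary \ref{cor1}}
Let $f=\sum_{k\ge0}f_k$ be a Littlewood--Paley decomposition. Put $u_k=e^{itP(D)}f_k$ and $a_k=2^{ks}\|f_k\|_p$. Since $p\ge2$, we have $\sum a_k^p\lesssim\|f\|_{W^{s,p}}^p$. In this proof convolutions are in $x$, and norms of solutions are taken over $\R^n\times[0,1]$. As in \cite{RS}, the frequencies can be summed because averaging in $x$ improves the estimate. We claim that for some $c>0$
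\begin{equation}\label{gain}
\big\||u_k|*w_{2^{j-k}}\big\|_p\lesssim2^{-cj}a_k,\qquad0\le j\le k .
\end{equation}

Rescale, with $R=2^{km}$ and $\phi(\xi)=2^{-km}P(2^k\xi)$. Let $\chi$ be a fixed cut-off to an annulus, or to a ball if $k=0$. The phases are uniformly smooth near $\supp\chi$. For $|t|\le R$ and a ball $B$ of radius $2^j$,
\[
\frac1{|B|}\int_B|U(t)\chi(D)g|\lesssim(1+2^{-j}R)^{n/2}\|g\|_\infty\lesssim2^{-j\min(1,m)n/2}R^{n/2}\|g\|_\infty .
\]
To see this, use the $L^2$ bound for the part of $g$ within distance $CR$ of $B$, and the decay of the kernel for the rest. So the sublinear operator $g\mapsto|U(t)\chi(D)g|*w_{2^j}$ gains a power of $2^{-j}$ on $L^\infty$. It also satisfies \eqref{LS} at an exponent in $(p_n,p)$, by Theorem \ref{thm}. Marcinkiewicz interpolation and scaling back give \eqref{gain}.

Let $V_k=|u_k|*w_{2^{-k}}$, so that $|u_k|\lesssim V_k$ by \eqref{lc}. Pointwise,
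\[
\Big(\sum_kV_k\Big)^p\le p\sum_kV_k\Big(\sum_{l\le k}V_l\Big)^{p-1}\lesssim\sum_k\sum_{j=0}^k2^{cj/2}V_kV_{k-j}^{p-1}.
\]
The function $V_{k-j}$ varies by a bounded factor on spatial cubes of side $2^{j-k}$. Hence \eqref{gain} gives
\[
\iint V_kV_{k-j}^{p-1}\lesssim\iint(|u_k|*w_{2^{j-k}})V_{k-j}^{p-1}\lesssim2^{-cj}a_ka_{k-j}^{p-1}.
\]
Summing in $k$ and then in $j$, we obtain $\|\sum u_k\|_p^p\lesssim\sum a_k^p$. \qed

\subsection{Proof of Corollary \ref{cor2}}

\begin{lemma}\label{BR}
If \eqref{LS2} holds for some $\phi,\chi,p$ and $\sigma$, then $m_\alpha$ is a Fourier multiplier of $L^p(\R^{n+1})$ for $\alpha>\max\{\sigma,0\}$.
\end{lemma}

\begin{proof}
Write $\beta(s)s_+^\alpha=\int g(t)e^{-its}\,dt$, where $|g(t)|\lesssim(1+|t|)^{-1-\alpha}$. Then
\[
m_\alpha(D)H(x,y)=\int g(t)\,\big[U(t)\chi(D)H(\cdot,y-t)\big](x)\,dt .
\]
Consider the part of the integral with $1+|t|\sim R$. Apply H\"older's inequality in $t$, replace $y-t$ by $y$, and use \eqref{LS2} for each $y$. This shows that its $L^p$ norm is $\lesssim R^{\sigma-\alpha}\|H\|_p$. Now sum over dyadic $R$.
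\end{proof}

Let $d=n+1$. By duality we may assume $p\ge p_n$. After a partition of unity and a rotation, we have $\varrho=h\cdot(\tau-\phi(\xi))$ near the zero set, with $\phi$ smooth and $h$ smooth and positive. Smooth compactly supported factors are harmless, so it suffices to treat $m_\alpha$. By Theorem \ref{thm}, \eqref{LS2} holds for every $\sigma>n\gamma-1/p=d\gamma-1/2$. Lemma \ref{BR} finishes the proof. \qed

\subsection{Proof of Theorem \ref{neg}}
For $j\ge1$ let $N_j=2^{j^2}$ and $\lambda_j=2^{-j}/N_j$, and let $y_j=(2^{-j},0,\dots,0)\in\R^\ell$. Products of Rudin--Shapiro polynomials \cite{Ru} provide signs $\varepsilon_{j,\nu}$, $\nu\in\{0,\dots,N_j-1\}^\ell$, such that
\[
P_j(x)=\sum_\nu\varepsilon_{j,\nu}e^{i\nu\cdot x}\quad\text{satisfies}\quad\|P_j\|_\infty\lesssim N_j^{\ell/2}.
\]
Let $o$ be the centre of $(0,1)^\ell$, and choose a real $h\in C_c^\infty((0,1)^\ell)$ with $h(o)=1$. For small $c_0>0$ define
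\[
\psi(y)=-c_0\sum_{j\ge1}\frac{\lambda_j^k}j\sum_\nu\frac{1+\varepsilon_{j,\nu}}2\,h\Big(\frac{y-y_j}{\lambda_j}-\nu\Big).
\]
The bumps have disjoint supports, and the $j$th block has $C^k$ norm $O(c_0/j)$. So $\psi\in C_c^k$, with norm $O(c_0)$.

Suppose that $\alpha>0$ and that $m_\alpha$ is a multiplier of $L^p(\R^{n+1})$. It is continuous. By de Leeuw's theorem \cite{dL}, its restrictions to the translated lattices
\[
\{(y_j+\lambda_j(\nu+o),0,0):\nu\in\Z^\ell\}\subset\R^\ell\times\R^{n-\ell}\times\R
\]
are multipliers of $L^p(\mathbb T^\ell)$, with norms bounded uniformly in $j$. The form $Q$ vanishes on these lattices. So, for large $j$, the value of the multiplier at $\nu\in\{0,\dots,N_j-1\}^\ell$ is $(c_0\lambda_j^k/j)^\alpha(1+\varepsilon_{j,\nu})/2$. The multiplier therefore sends $P_j$ to
\[
\frac12\Big(\frac{c_0\lambda_j^k}j\Big)^\alpha\Big(P_j(x)+\sum_\nu e^{i\nu\cdot x}\Big).
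\]
The last sum has $L^p$ norm $\gtrsim N_j^{\ell(1-1/p)}$, which is much larger than $\|P_j\|_p$ since $p>2$. So the multiplier norm is
\[
\gtrsim(c_0/j)^{\alpha}\,2^{-jk\alpha}N_j^{\ell\gamma-k\alpha}.
\]
This is unbounded in $j$ if $\alpha<\ell\gamma/k$, which proves the assertion about $m_\alpha$. The failure of \eqref{LS2} for $\sigma<\ell\gamma/k$ now follows from Lemma \ref{BR}. \qed

\end{document}
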